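\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\title[Blow-up for the cubic Dirac equation]{Finite time blow-up for the cubic Dirac equation in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Soler's cubic Dirac equation has smooth, compactly supported solutions which blow up in finite time. This holds in every space dimension $d\ge2$, for every mass and for both signs of the coupling, and the $L^2$-norm can be arbitrarily small. The Thirring and Nambu--Jona-Lasinio models are covered as well. In the proof, a train of thin pulses acts on a much smaller wave as a chain of point interactions. The collision reduces to a Volterra equation for a two-component amplitude (the ``charge''), whose growing solution builds a new train at a smaller scale.
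\end{abstract}

\maketitle

\section{Introduction.}

Dirac equations with a cubic self-interaction were proposed as models of interacting fermions by Thirring \cite{Th}, Soler \cite{So}, and Gross and Neveu \cite{GN}. Their energy has no sign, and the only coercive conserved quantity is the $L^2$-norm. In one space dimension this norm is scale invariant, and smooth solutions of these models are global \cite{De,Ca,Hu,ZZ}. For more general 1-D nonlinearities, Huh and Pelinovsky \cite{HP} excluded bounded self-similar blow-up profiles.

In dimension $d\ge2$ the $L^2$-norm is supercritical. After \cite{EV,MNO}, global existence and scattering for small data in the critical spaces $H^{1/2}(\R^2)$ and $H^1(\R^3)$ were proved by Bejenaru and Herr \cite{BH1,BH2} and by Bournaveas and Candy \cite{BC}. Large global solutions are known near special spinors on which the nonlinearity vanishes \cite{CG,DO2,CH}. Blow-up has been proved for a nonlinearity which breaks gauge invariance \cite{DO1}. To our knowledge it has remained open whether all smooth solutions of the physical cubic models are global when $d\ge2$.

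In this paper we show that they are not. Let $\alpha_1,\dots,\alpha_d,\beta$ be anticommuting Hermitian matrices whose square is the identity. The Soler model is
\begin{equation}\label{soler}
i\p_t\psi=-i\sum_{j=1}^d\alpha_j\p_{z_j}\psi+m\beta\psi-\lambda\langle\psi,\beta\psi\rangle\beta\psi,
\qquad z\in\R^d,\quad m\in\R,\quad\lambda\in\R\setminus\{0\}.
\end{equation}
Our result is the following (see Th.~\ref{t:main} for the precise statement):

\medskip
\emph{For every $d\ge2$ there are data in $C_c^\infty(\R^d)$ for which the solution of \eqref{soler} becomes unbounded in finite time.}
\medskip

One step of the proof resembles an idea of Cacciapuoti, Carlone, Noja and Posilicano \cite{CCNP}. They concentrate the nonlinearity of the 1-D Dirac equation at one point. The field is then free elsewhere, it satisfies a matrix jump condition at that point, and the dynamics reduces to a Volterra equation for a two-component variable, the charge. We use no theorem from \cite{CCNP}, but a similar jump condition occurs in \eqref{soler}. A pulse with a fixed real polarization acts on a weak wave crossing it through a unipotent jump matrix. Pulses with two alternating polarizations give a hyperbolic product of such matrices, and so they amplify the weak wave exponentially.

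Two further devices turn the amplified wave into the next amplifier. First, it is supported in a thin strip. The old train crosses the strip transversally and is hardly disturbed, while the next wave runs along the strip and interacts strongly. This needs three characteristic directions, hence $d\ge2$. Second, the last pulse of each train is present only on alternate channels. This gives the amplified wave the two polarizations it needs. Repeating the process at decreasing scales produces the singularity.

Several ingredients are borrowed. The expansions are those of multiphase nonlinear geometric optics \cite{JMR,Ra}, and the loss of derivatives is handled by smoothing, as in Nash's method. The error estimate uses Alinhac's ghost weight \cite{Al}. Solving backward from the singular time goes back to Merle \cite{Me}. Cascades in which each scale activates the next were used for fluid equations by Tao \cite{Ta} and by C\'ordoba and Mart\'inez-Zoroa \cite{CM}. The internal $SL_2(\R)\cong SU(1,1)$ symmetry of \eqref{soler} was found by Galindo \cite{Ga}.

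The paper is organized as follows. In Section 2 we write the planar equation in characteristic coordinates, define the trains of pulses and solve the linear charge equation (Prop.~\ref{p:charge}). In Section 3 we construct the nonlinear collision to high order, show that it produces a new train, remove the error and prove the main theorem. Section 4 applies the result to the usual models. Appendix A contains the weighted energy estimate.

We use the following conventions.
\begin{itemize}
\item $\det(a,b)=a_1b_2-a_2b_1$ for $a,b\in\R^2$, and $\mathbb C$ is identified with $\R^2$.
\item The construction has three parameters. The integer $A\ge4$ is an absolute constant, fixed in Lemma \ref{l:back}. The integer $N\ge N_0$ is large in terms of $A$. The number $\e\le\e(N)$ is small in terms of $N$.
\item $C$ is a constant independent of $A,N,\e$. The constant $C_N$ may depend on $A$, on $N$ and on the number of derivatives taken, but not on $\e$.
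\item We use these standard facts on semilinear symmetric hyperbolic systems \cite{Ra}. Data in $C_c^\infty$ give a unique maximal smooth solution, in both time directions. It continues as long as it stays bounded, and its $H^s$-norms are controlled by their initial values and its $L^\infty$-norm. Smooth solutions are unique in domains of dependence.
\end{itemize}

\section{The planar Dirac equation and a chain of point interactions.}

The matrices $\alpha_1,\alpha_2,\beta$ have a common invariant subspace of dimension two. In a suitable orthonormal basis they act on it as the Pauli matrices $\sigma_3,\sigma_1,\pm\sigma_2$. The sign is absorbed by changing $m$ into $-m$. We look for solutions $\psi=(\psi_1,\psi_2)$ with values in this subspace which depend only on $(t,z_1,z_2)$. Then $\langle\psi,\sigma_2\psi\rangle=2\det(\psi_1,\psi_2)$.

Put $(v,u)=\sqrt{2|\lambda|}\,(\psi_1,\psi_2)$, taking complex conjugates if $\lambda<0$, and set
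\[
t=x_0+x_1+2x_2,\qquad z_1=x_0-x_1,\qquad z_2=2x_2,\qquad \p_y:=\p_2-\p_0-\p_1 .
\]
Equation \eqref{soler} becomes $\cE=(\cE_1,\cE_2)=0$, where $v,u$ take values in $\R^2$ and
\begin{equation}\label{sys}
\cE_1=\p_0v+\tfrac12\p_yu-Su,\qquad \cE_2=\p_1u+\tfrac12\p_yv+Sv,\qquad S=\det(v,u)-m .
\end{equation}
After a dilation we may assume $|m|\le1$. All estimates below are uniform in such $m$.

We shall use the functions
\[
\tau=x_0+x_1+x_2,\qquad\xi=x_1+x_2,\qquad\eta=x_0+x_2 .
\]
The future light cone is $\{x_0x_1+x_1x_2+x_2x_0\ge0,\ \tau\ge0\}$. It contains the positive octant, and $|x|\le\tau$ on it. The system \eqref{sys} is symmetric hyperbolic with respect to $\tau$, which we use as the time variable. Its current
\begin{equation}\label{current}
J(v,u)=\big(|v|^2-u\cdot v,\ |u|^2-u\cdot v,\ u\cdot v\big)
\end{equation}
is divergence free on solutions. Its density $J^\tau=|v|^2+|u|^2-u\cdot v$ is positive definite.

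Given $\e>0$, $\Lambda\in\R$ and $G\in SL_2(\R)$, define $(v',u')=\cR(v,u)$ by
\begin{equation}\label{R}
(x_0',x_1',x_2')=\e^{-2}(x_1-\Lambda,\ x_2,\ x_0),\qquad v'=\e G(u-v),\qquad u'=-\e Gv .
\end{equation}
Substitution shows that, with the mass $m'=\e^2m$,
\begin{equation}\label{cov}
\cE_1'=\e^3G\,\cE_2,\qquad\cE_2'=-\e^3G(\cE_1+\cE_2).
\end{equation}
So $\cR$ is a symmetry. Note that $\tau'=\e^{-2}(\tau-\Lambda)$ and $\xi'=\e^{-2}\eta$.

\subsection*{Trains of pulses.}
We set
\[
M=\lceil N\log(1/\e)\rceil,\qquad\Lambda=2M+4,\qquad k=\e^{-10A},\qquad s=\lfloor\sqrt N\rfloor .
\]
The parameters of the next generation are $\e'=\e^A$ and any $N'\in\{N,N+1\}$. Primed quantities are defined from $(\e',N')$ by the same formulas. We also put $K=k'\e^{-2}$, so that $K\eta=k'\xi'$.

A \emph{profile} is a smooth function $Z=(v,u)$ of $x$ and of two angles $\theta_1,\theta_2\in\R/2\pi\mathbb Z$. It represents the field $Z(x,k\xi,K\eta)$. Accordingly, on profiles we define
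\[
\cE_1=(\p_0+K\p_{\theta_2})v+\tfrac12\p_yu-Su,\qquad\cE_2=(\p_1+k\p_{\theta_1})u+\tfrac12\p_yv+Sv .
\]
Identity \eqref{cov} remains true for profiles independent of $\theta_1$, with $\theta_1'=\theta_2$. For profiles, $\p^\gamma$ includes derivatives in the angles.

Fix three smooth functions:
\begin{itemize}
\item $\chi\in C_c^\infty(0,1)$, real, with $\int\chi^2=1$;
\item $\chi_0\in C_c^\infty(-1,1)$, with values in $[0,1]$ and equal to $1$ on $[-\frac12,\frac12]$;
\item $\chi_1$, $2$-periodic with values in $[0,1]$, equal to $0$ on $\operatorname{supp}\chi$ and to $1$ on $1+\operatorname{supp}\chi$.
\end{itemize}
The envelope of a train is
\[
\rho(x_1,x_2)=\chi_0(x_2/\e)\Big(\sum_{l=0}^{2M-1}\chi(x_1-l)+\chi(x_1-2M)\,\chi_1(x_2/\e^2)\Big).
\]
Its polarizations are $e_l=\sqrt{5/2}\,(1,0)$ for even $l$ and $e_l=\sqrt{5/2}\,(0,1)$ for odd $l$.

\begin{definition}\label{d:train}
An \emph{$(\e,N)$-train} is a profile $Z=(v,u)(x,\theta_1)$, defined for $-4\le\tau\le\Lambda+2$, which changes sign under $\theta_1\mapsto\theta_1+\pi$ and satisfies the following conditions.
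\begin{enumerate}
\item[(T1)] $Z$ is supported in $\{0\le x_1\le2M+1,\ |x_2|\le\e\}$.
\item[(T2)] For $|\gamma|\le2N^2$ one has $|\p^\gamma u|\le k^{-1/2}\e^{-3|\gamma|}$ and, if $\gamma\ne0$, $|\p^\gamma v|\le\e^{-3|\gamma|}$.
\item[(T3)] There is a measurable $P:\R\to\R^2$, with $|P-e_l|\le\e^{1/(8A)}$ on each $[l,l+1)$, such that
\[
|v-\sqrt2\,\cos\theta_1\,\rho(x_1,x_2)P(x_1)|\le\e^{1/4}.
\]
\item[(T4)] $|\p^\gamma\cE(Z)|\le\e^{N^2}$ for $|\gamma|\le s$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:first}
There exists an $(\e,N)$-train.
\end{lemma}
\begin{proof}
Let $P=e_l$ on $[l,l+1)$. We look for $Z=(fP,gP)$, with real scalar $f,g$ supported in $\operatorname{supp}\rho$. Then $\det(v,u)=0$ and the equations are linear. Start from $f_0=\sqrt2\rho\cos\theta_1$, $g_0=0$, and define
\[
g_{i+1}=-(k\p_{\theta_1})^{-1}\big(\p_1g_i+\tfrac12\p_yf_i-mf_i\big),\qquad
f_{i+1}=f_0-\int_0^{x_0}(\tfrac12\p_y+m)g_{i+1}\,dx_0 .
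\]
Here $\p_{\theta_1}^{-1}$ is the inverse on functions of mean zero. On the region considered $|x_0|\le CM$. Induction gives
\[
|\p^\gamma(f_{i+1}-f_i)|+M\e^{-2}|\p^\gamma(g_{i+1}-g_i)|\le C_{N,i}\,(M\e^{-4}/k)^{i+1}\e^{-2|\gamma|}.
\]
The pair $(f_{i+1},g_{i+1})$ solves the first equation exactly. Its error in the second is $\p_1(g_{i+1}-g_i)+(\frac12\p_y-m)(f_{i+1}-f_i)$. So (T1)--(T4) hold for $i=N^2$.
\end{proof}

From now on $Z$ is an arbitrary $(\e,N)$-train. We convolve it in $(x,\theta_1)$, at scale $\e^4$, with a compactly supported smooth kernel of integral one whose moments of orders $1,\dots,2N^2$ vanish. The result $Z_b=(v_b,u_b)$ is considered on
\[
\Omega=\{-3\le\tau\le\Lambda+1\},
\]
and it is supported in the tube
\[
\cP=\{-1\le x_1\le2M+2,\ |x_2|\le2\e\}.
\]
For \emph{every} $\gamma$,
\begin{equation}\label{moll1}
|\p^\gamma v_b|\le C_N\e^{-4|\gamma|},\qquad|\p^\gamma u_b|\le C_Nk^{-1/2}\e^{-4|\gamma|}.
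\end{equation}
By (T2) and Taylor's formula, $|\p^\gamma(Z_b-Z)|\le C_N\e^{2N^2-4|\gamma|}$ for $|\gamma|\le s+1$. Hence
\begin{equation}\label{moll2}
|\p^\gamma(Z_b-Z)|+|\p^\gamma\cE(Z_b)|\le2\e^{N^2}\qquad(|\gamma|\le s).
\end{equation}

\subsection*{The charge equation.}
The new wave travels in the $x_1$-direction, inside the tube
\[
\cS=\Big\{|x_0|\le\e^2\e',\quad x_2/\e^2\in\bigcup_{l=0}^{2M'}(l+\operatorname{supp}\chi)\Big\}.
\]
We call the $l$-th piece of $\cS$ the \emph{$l$-th channel}. On $\cS$ we have $0\le x_2\le\e/2$, so $\chi_0(x_2/\e)=1$. The function $\chi_1(x_2/\e^2)$ equals $0$ on even channels and $1$ on odd channels.

Let $\av{\cdot}{i}$ denote the average in $\theta_i$. To leading order, the amplitude $q$ of the new wave solves
\begin{equation}\label{charge}
q(x_1)=q(-2)-\int_{-2}^{x_1}\cA\,q\;dx_1,\qquad\cA q:=\av{\det(v_b,q)\,v_b}{1},
\end{equation}
in which $x_0,x_2$ are parameters. We call $q$ the charge. Let $\Phi(x_1,\bar x_1)$ be the propagator of \eqref{charge}. Define the weight
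\[
W(x_1)=\begin{cases}4^{-M},&x_1\le0,\\2^{x_1-2M},&0\le x_1\le2M,\\1,&x_1\ge2M.\end{cases}
\]

\begin{proposition}\label{p:charge}
On $\cS$,
\begin{equation}\label{prop}
\|\Phi(x_1,\bar x_1)\|\le C\,W(x_1)/W(\bar x_1)\qquad(x_1\ge\bar x_1).
\end{equation}
Moreover, there exist $q_\circ\in\R^2$ with $|q_\circ|\le C4^{-M}$, a matrix $G\in SL_2(\R)$ with $\|G\|\le C$, and a measurable $P'$ with $|P'-e_l|\le\e'^{\,1/(8A)}$ on each $[l,l+1)$, such that
\begin{equation}\label{exit}
|G\,\Phi(2M+2,-2)\,q_\circ-P'(x_2/\e^2)|\le\e'^{\,1/3}\qquad\text{on }\cS .
\end{equation}
\end{proposition}
\begin{proof}
We compare $\cA$ with $\cA^Pq=\rho^2\det(P,q)P$, and with the operator $\cA^e$ obtained from $\cA^P$ by replacing $P$ by $e_l$ on $[l,l+1)$. By (T3) and \eqref{moll2},
\[
\|\cA-\cA^P\|\le C\e^{1/4},\qquad\|\cA^P-\cA^e\|\le C\e^{1/(8A)}.
\]
All three operators vanish unless $-1\le x_1\le2M+2$.

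For $\cA^e$, the quantity $\det(e_l,q)$ is constant across the $l$-th pulse. So this pulse acts as the jump condition $q\mapsto q-\det(e_l,q)e_l$. For even and odd $l$ the jump matrices are
\[
T_0=\begin{pmatrix}1&-5/2\\0&1\end{pmatrix},\qquad T_1=\begin{pmatrix}1&0\\5/2&1\end{pmatrix}.
\]
The matrix $T_1T_0$ has eigenvalues $-4$ and $-1/4$, and
\[
T_1T_0(1,2)=-4\,(1,2),\qquad T_0(1,2)=(-4,2).
\]
This proves \eqref{prop} for $\cA^e$.

Since $M\e^{1/(8A)}$ is small, Duhamel's formula and Gr\"onwall's inequality give \eqref{prop} for $\cA^P$ and $\cA$. They also show that the propagators of any two of these operators differ by at most $CM\delta\,W(x_1)/W(\bar x_1)$, where $\delta$ bounds the difference of the operators.

Start with the vector $\frac12(-4)^{-M}(1,2)$. For $\cA^e$ it exits as $\frac12(1,2)$ on even channels. On odd channels, where the last pulse is present, it exits as $\frac12(-4,2)$. The determinant of these two vectors is $5/2=\det(e_0,e_1)$.

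On $\cS$ the operator $\cA^P$ depends on $(x_0,x_2)$ only through the parity of the channel. So it also has just two exit vectors, and they lie within $CM\e^{1/(8A)}$ of the previous ones. Multiply the initial vector by a scalar close to $1$ so that their determinant is exactly $5/2$. This defines $q_\circ$. Let $G$ send the two exit vectors to $e_0$ and $e_1$. Then $\det G=1$ and $\|G\|\le C$.

Put $Q(x_0,x_2)=G\Phi(2M+2,-2)q_\circ$. On the $l$-th channel,
\[
|Q-e_l|\le CM\e^{1/4}\le\e^{1/8}=\e'^{\,1/(8A)}.
\]
Define $P'(x_2/\e^2)=Q(0,x_2)$ on the channels, and $P'=e_l$ on the rest of each $[l,l+1)$. By \eqref{moll1}, the operator $\cA$ varies by at most $C_N\e^{-4}\cdot\e^2\e'$ for $|x_0|\le\e^2\e'$. Therefore
\[
|Q(x_0,x_2)-Q(0,x_2)|\le C_NM\e^{-2}\e'\le\e'^{\,1/3},
\]
because $A\ge4$.
\end{proof}

\section{Blow-up for the Dirac equation with cubic nonlinearity.}

We first solve the nonlinear collision to high order. Let
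\[
\kappa=\e^{-2A-2}.
\]
A profile $f$ on $\Omega$ is \emph{admissible} if $f-\av f1$ is supported in $\cP$ and $f-\av f2$ is supported in $\cS$. For an admissible $f$ we write $f=\cO(a)$ if, for every $\gamma$,
\[
|\p^\gamma f|\le C_N\,a\,\kappa^{|\gamma|},\qquad|\p^\gamma(f-\av f2)|\le C_N\,a\,W\kappa^{|\gamma|}.
\]
Admissibility is preserved by products, derivatives, averages and $\p_{\theta_i}^{-1}$. We have $\cO(a)\cO(b)=\cO(ab)$, a derivative costs a factor $\kappa$, and the other two operations cost nothing. By \eqref{moll1}, $v_b=\cO(1)$ and $u_b=\cO(k^{-1/2})$.

A profile is \emph{odd} if it changes sign when both angles are shifted by $\pi$. An odd profile has zero mean over the two angles. So, if $f=\cO(a)$ is odd, then $\av f2$ is supported in $\cP$, while $\av f1$ is supported in $\cS$ and obeys the bounds with the weight $W$.

Let $f=\av f1=\cO(a)$ be odd. Then
\begin{equation}\label{volt}
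(\p_1+\cA)q=f,\quad q|_{x_1=-2}=0\qquad\Longrightarrow\qquad q=\cO(Ma).
\end{equation}
Indeed, the bound on $|q|$ follows from \eqref{prop}. For derivatives in $x_0,x_2,\theta_2$ we differentiate the equation and argue by induction, using \eqref{moll1} and $M\e^{-4}\le\kappa$. Derivatives in $x_1$ are read off from the equation.

The \emph{seed} of the new wave is the initial condition
\begin{equation}\label{seed}
q|_{x_1=-2}=\e^{-1}\sqrt2\,\cos\theta_2\;\rho'(x_2/\e^2,x_0/\e^2)\;q_\circ .
\end{equation}
It is supported in $\cS$, and each derivative costs at most $\kappa$. Let $q_0$ solve $(\p_1+\cA)q_0=0$ with this datum. The argument just given shows that
\begin{equation}\label{q0}
q_0=\cO(\e^{-1}),\qquad|q_0|\le C\e^{-1}.
\end{equation}

A \emph{quadruple} $X=(p,q,\tilde p,\tilde q)$ consists of odd admissible profiles which vanish for $x_0<-\e^2\e'$ and satisfy
\[
p=\av p2,\qquad q=\av q1,\qquad\av{\tilde p}2=0,\qquad\av{\tilde q}1=0 .
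\]
It determines the profile $Z_X=(v_b+p+\tilde p,\ u_b+q+\tilde q)$. We say that $X$ has \emph{size} $a$ if
\[
p=\cO(a\e'^{\,1/2}),\qquad q=\cO(a\e^{-1}),\qquad\tilde p,\tilde q=\cO(ak^{-1/2}).
\]

\begin{lemma}\label{l:coll}
There is a quadruple $X$ such that $X-(0,q_0,0,0)$ has size $\e'^{\,1/3}$, $\tilde p=\cO(\kappa\e^{-1}K^{-1})$, and
\begin{equation}\label{res}
|\p^\gamma(\cE(Z_X)-\cE(Z_b))|\le\e'^{\,(N+1)^2+1}\qquad(|\gamma|\le s').
\end{equation}
\end{lemma}
\begin{proof}
Let $F_1$ and $F_2$ be the increments of $\frac12\p_yu-Su$ and $\frac12\p_yv+Sv$ from $Z_b$ to $Z_X$. They are odd, admissible, and vanish for $x_0<-\e^2\e'$. The equation $\cE(Z_X)=\cE(Z_b)$ is equivalent to
\begin{equation}\label{four}
\begin{aligned}
\p_0p&=-\av{F_1}2,&\qquad K\p_{\theta_2}\tilde p&=-\p_0\tilde p-F_1+\av{F_1}2,\\
(\p_1+\cA)q&=\cA q-\av{F_2}1,&k\p_{\theta_1}\tilde q&=-\p_1\tilde q-F_2+\av{F_2}1 .
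\end{aligned}
\end{equation}
Define $\mathcal T(X)$ by inserting $X$ on the right and solving for the quadruple on the left. We take $p=0$ for $x_0\le-1$ and impose \eqref{seed} on $q$. The tubes $\cP$ and $\cS$ are invariant under translations in $x_0$ and $x_1$, respectively. Hence $\mathcal T(X)$ is again a quadruple.

Suppose that $X,\bar X$ have size $1$ and that $X-\bar X$ has size $a$. We claim that $\mathcal T(X)-\mathcal T(\bar X)$ has size $a\e'^{\,1/3}$. In checking this we use
\[
k^{-1/2}\kappa\e^{-1}=\e^{3A-3}\le\e'^{\,2}.
\]

\emph{The components $\tilde p,\tilde q$.} Each of the four right-hand sides of \eqref{four} changes by $\cO(a\kappa\e^{-1})$. Since $K\ge k$, these two components change by $\cO(a\kappa\e^{-1}k^{-1})=\cO(a\e'^{\,2}k^{-1/2})$.

\emph{The component $p$.} Since $\av q2=0$,
\[
\av{F_1}2=-\av{\det(v_b+p,q)\,q}2+R_1,
\]
where every term of $R_1$ contains $\tilde p$, $\tilde q$ or $u_b$. So $R_1$ changes by $\cO(ak^{-1/2}\kappa)$, and its integral in $x_0$ changes by $\cO(aM\e'^{\,2})$. The first term changes by $\cO(a\e^{-2})$, but it is supported in $|x_0|\le\e^2\e'$. Its integral therefore changes by $\cO(a\e')$. Derivatives commute with the integration, because the integrands vanish near $x_0=-1$. Thus $p$ changes by $\cO(a\e')$.

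\emph{The component $q$.} Since $\av p1=0$,
\[
\av{F_2}1-\cA q=\av{\det(v_b+p,q)(v_b+p)-\det(v_b,q)v_b}1+R_2,
\]
where $R_2$ is of the same type as $R_1$. Each monomial in the first term contains both $p$ and $q$. So the whole expression changes by $\cO(a\e'^{\,1/2}\e^{-1})$. By \eqref{volt}, $q$ changes by $\cO(aM\e'^{\,1/2}\e^{-1})$. This proves the claim.

Let $X_0=0$ and $X_{i+1}=\mathcal T(X_i)$. Then $X_1=(0,q_0,0,0)$ has size $1$. By induction, $X_{i+1}-X_i$ has size $\e'^{\,i/3}$. Take $X=X_{n+1}$ with $n=6(N+1)^2$. Only finitely many steps are made, so all constants are of the form $C_N$.

The bound on $\tilde p$ follows from its equation. The error of $X$ in \eqref{four} is the change of the right-hand sides from $X_n$ to $X_{n+1}$, which is $\cO(\e'^{\,n/3}\kappa\e^{-1})$. Since $\kappa\le\e'^{\,-5/2}$, this gives \eqref{res}.
\end{proof}

The profile $Z_X$ is supported in $\cP\cup\cS$. For $|\tau-\Lambda|\le1$ the two tubes lie on opposite sides of the plane $x_1=2M+\frac52$. For these times, let $Z^+$ equal $Z_X$ on $\{x_1>2M+\frac52\}$ and zero elsewhere. There $Z_X=(\tilde p,q)$, and it does not depend on $\theta_1$. From now on $\cR$ is the map \eqref{R}, with the matrix $G$ of Prop.~\ref{p:charge}.

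\begin{lemma}\label{l:new}
$Z'=\cR Z^+$ is an $(\e',N')$-train for the mass $\e^2m$.
\end{lemma}
\begin{proof}
The slab $-4\le\tau'\le\Lambda'+2$ is contained in $|\tau-\Lambda|\le1$. There
\[
v'=\e G(q-\tilde p),\qquad u'=-\e G\tilde p .
\]
The profile $Z'$ is odd, and (T1) follows from the definition of $\cS$.

Each derivative in the new variables costs at most $\kappa\le\e'^{\,-5/2}$. Moreover $\e q=\cO(1)$ and $\e\tilde p=\cO(\kappa/K)$, where $\kappa/K=\e'^{\,-2}/k'$. This gives (T2).

By Lemma \ref{l:coll}, $|v'-\e Gq_0|\le C_N\e'^{\,1/3}$. For $x_1\ge2M+2$,
\[
\e Gq_0=\sqrt2\,\cos\theta_2\;\rho'(x_1',x_2')\;G\Phi(2M+2,-2)q_\circ .
\]
So (T3) follows from \eqref{exit}. Finally $Z_b=0$ on $\{x_1>2M+2\}$, and (T4) follows from \eqref{res} and \eqref{cov}.
\end{proof}

Next we pass to exact solutions, going backward in time. The approximate solution is
\[
\psi_a=(v_a,u_a)=Z_X(x,k\xi,K\eta).
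\]
Put $B=20A^2$ and $I=[-\e^2,\ \e^2(2M'+2)]$, and note that $\eta\in I$ on $\cS$. By (T3), \eqref{q0} and Lemma \ref{l:coll}, there is an absolute constant $C_1$ such that
\begin{equation}\label{appr}
|v_a|^2\le C_1,\qquad|u_a|^2\le C_1\big(1+\e^{-2}\mathbf 1_I(\eta)\big),\qquad|\p^\gamma\psi_a|\le C_N\e^{-1-(B-3)|\gamma|}.
\end{equation}
Let $C_0=10C_1$. From here on, derivatives and norms of fields are taken on the planes $\tau=\text{const}$.

We say that a field $\psi\in C_c^\infty(\{\tau=-3\})$ is \emph{close to the train $Z$} if
\begin{equation}\label{close}
\sum_{|\gamma|\le s}\big\|\omega\,\p^\gamma\big(\psi-Z(x,k\xi)\big)\big\|_{L^2}\le\e^N,\qquad
\omega=\begin{cases}1,&\xi<-2,\\e^{C_0M},&\xi\ge-2.\end{cases}
\end{equation}
The weight allows a larger error in the region $\xi<-2$, which is where the seed lies. The plane $\tau'=-3$ is the plane $\tau=\tau_1:=\Lambda-3\e^2$.

\begin{lemma}\label{l:back}
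If the absolute constant $A$ is large enough, the following holds. Let $\psi'$ be close to $Z'$. Then \eqref{sys} has a smooth solution $\psi$ on $-3\le\tau\le\tau_1$ such that:
\begin{enumerate}
\item[(i)] $\psi=\cR^{-1}\psi'$ on $\{\tau=\tau_1,\ x_1>2M+\frac52\}$;
\item[(ii)] $\|\psi-\psi_a\|_{H^s}\le\e^N$ for $-3\le\tau\le\tau_1$;
\item[(iii)] $\psi|_{\tau=-3}$ is close to $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
We solve backward for $\psi=\psi_a+w$, with
\[
w|_{\tau=\tau_1}=\cR^{-1}\big(\psi'-Z'(x',k'\xi')\big).
\]
Then (i) holds. Let $h(\eta)=2C_1\e^{-2}\int_{-\infty}^\eta\mathbf 1_I$, and let $\|\cdot\|_*$ be the norm \eqref{star} with weight $e^h$.

We have $h=0$ for $\xi'\le-1$, and $0\le h\le C_0M'$ everywhere. Thus $e^h\le\omega'$, and \eqref{close} for $\psi'$ gives
\[
\|w(\tau_1)\|_*\le C_N\e'^{\,N'}\le C_N\e^{AN}.
\]
By \eqref{moll2} and \eqref{res}, the error $F=\cE(\psi_a)$ satisfies
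\[
\int_{-3}^{\tau_1}\|F\|_*\,d\tau\le C_NM^2e^{C_0M'}\e^{N^2}\le\e^{AN},
\]
because $N$ is large in terms of $A$.

The time interval has length at most $2M+7$. So Prop.~\ref{p:energy} gives an absolute constant $C_2$ such that
\[
\|w(\tau)\|_*\le C_N\e^{(A-C_2)N}
\]
as long as (ii) holds on $[\tau,\tau_1]$. We now fix $A\ge\max\{4,\,C_0+C_2+3\}$. For large $N$ we have $Bs\le N/10$. Therefore
\begin{equation}\label{wsmall}
\sum_{|\gamma|\le s}\|\p^\gamma w\|_{L^2}\le\e^{(C_0+2)N}.
\end{equation}
This holds at $\tau_1$ and is stronger than (ii). By continuity the solution exists down to $\tau=-3$, and \eqref{wsmall} holds throughout.

For (iii) we write, at $\tau=-3$,
\[
\psi-Z=w+(Z_b-Z)+(Z_X-Z_b),
\]
where the profiles are evaluated at the phases. By \eqref{wsmall} and \eqref{moll2}, the first two terms contribute at most $C_N\e^{2N}$ to \eqref{close}.

The $\theta_2$-average of the third term is supported in $\cP\cap\{x_0\ge-\e^2\e'\}$, which does not meet $\tau=-3$. So the third term is supported in $\cS$ and carries the weight $W$. On $\cS\cap\{\tau=-3\}$ we have $\xi<-2$ and $x_1<0$. Hence $\omega=1$ and $W=4^{-M}$ there, and the contribution of this term is at most
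\[
C_N4^{-M}\e^{-1-Bs}\le C_N\e^{(\log4-1/10)N-1}.
\]
Since $\log4>1.38$, the three contributions add up to less than $\e^N$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{t:main}
Let $d\ge2$, $m\in\R$, $\lambda\ne0$ and $\delta>0$. There exists $\psi_\circ\in C_c^\infty(\R^d)$, supported in $\{|z|<\delta\}$ and with $\|\psi_\circ\|_{L^2}<\delta$, such that the maximal smooth solution of \eqref{soler} with $\psi(0)=\psi_\circ$ has lifespan $T_*<\delta$. In particular
\[
\limsup_{t\uparrow T_*}\|\psi(t)\|_{L^\infty}=+\infty .
\]
\end{theorem}
\begin{proof}
\emph{The sequence of trains.} Fix $N_0$ large and $\e_0\le\e(N_0)$, and put $\e_{j+1}=\e_j^A$. Let $N_{j+1}=N_j+1$ if $\e_{j+1}\le\e(N_j+1)$, and let $N_{j+1}=N_j$ otherwise. Then $\e_j\le\e(N_j)$ for every $j$, and $N_j\to\infty$.

Lemmas \ref{l:first} and \ref{l:new} give $(\e_j,N_j)$-trains $Z_j$, maps $\cR_j$ and approximate solutions $\psi_{a,j}$. The train $Z_j$ is written in the $j$-th system of coordinates, obtained by applying $\cR_0,\dots,\cR_{j-1}$. The $j$-th \emph{slab} is $-3\le\tau\le\Lambda_j-3\e_j^2$ in these coordinates. Consecutive slabs are adjacent.

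The origins of the coordinate systems converge to a point $x_*$. In the $j$-th coordinates,
\[
x_*=(0,\Lambda_j,0)+y_j,
\]
where $y_j$ has nonnegative entries whose sum is
\[
\e_j^2\big(\Lambda_{j+1}+\e_{j+1}^2\Lambda_{j+2}+\cdots\big)\le\e_j .
\]
The slabs fill the time interval from their start up to $\tau(x_*)$. Let $\mathcal C$ be the closed backward light cone with vertex $x_*$. On the upper face of the $j$-th slab, the points of $\mathcal C$ are within distance $2\e_j$ of $x_*$. So they satisfy
\begin{equation}\label{inside}
x_1>2M_j+3 .
\end{equation}

\emph{The exact solution.} For each $n$, the field represented by $Z_n$ is close to $Z_n$. Applying Lemma \ref{l:back} successively for $j=n-1,\dots,0$, we get exact solutions $\psi_j^n$ on the slabs $j<n$, with
\begin{equation}\label{limit}
\|\psi_j^n-\psi_{a,j}\|_{H^{s_j}}\le\e_j^{N_j}.
\end{equation}
In particular, on each slab they are bounded uniformly in $n$.

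Fix $j$ and an integer $r$, and choose $i\ge j$ with $s_i\ge r$. By \eqref{limit}, $\psi_i^n$ is bounded in $H^r$ uniformly in $n$. At each interface, the final datum of the earlier slab is the transform of the initial value of the later one, plus a smooth function independent of $n$. So persistence of regularity carries the $H^r$ bound back through the finitely many slabs $i-1,\dots,j$.

A diagonal subsequence therefore converges in $C^\infty_{\rm loc}$ on every slab. The limits $\psi_j$ are smooth solutions and satisfy \eqref{limit}. By Lemma \ref{l:back}(i) and \eqref{inside}, consecutive ones agree on their interface in a neighbourhood of $\mathcal C$. By the equation, all their derivatives agree there too. Returning to the original variables, we obtain one smooth solution $\Psi$ of \eqref{sys} in a neighbourhood of $(\mathcal C\setminus\{x_*\})\cap\{\tau>-3\}$.

\emph{The solution is unbounded.} In the $j$-th coordinates, the points $(0,x_1,0)$ with $0<x_1<1$ belong to $\mathcal C$. At these points (T3), Lemma \ref{l:coll} and \eqref{limit} show that the $v$-component of $\psi_j$ is
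\[
\sqrt2\,\cos(k_jx_1)\,\chi(x_1)\,e_0+o(1)\qquad(j\to\infty).
\]
Its supremum is bounded below by a constant $c>0$. Undoing \eqref{R}, we find points of $\mathcal C$ converging to $x_*$ at which
\[
|\Psi|\ge c\,C^{-j}\prod_{i<j}\e_i^{-1}\longrightarrow+\infty .
\]

\emph{The initial datum.} At the start of the $j$-th slab, the $L^2$-norm of $\psi_j$ is bounded by an absolute constant. So the flux of $J(\Psi)$ through the corresponding section of $\mathcal C$ is at most $C^{j+1}\prod_{i<j}\e_i^2$, which tends to zero. The current is conserved, and its outgoing flux through the lateral boundary of $\mathcal C$ is nonnegative. It follows that the $L^2$-norm of $\Psi$ on the disc
\[
D_\varrho=\mathcal C\cap\{t=t(x_*)-\varrho\}
\]
tends to zero as $\varrho\downarrow0$. Here $t$ is the physical time.

Choose $\varrho$ small and translate the centre of $D_\varrho$ to $t=0$, $z=0$. Multiply the spinor corresponding to $\Psi|_{t=0}$ by a smooth cutoff which equals $1$ on $D_\varrho$ and is supported in a slightly larger disc. If $d\ge3$, multiply also by a cutoff in $z'=(z_3,\dots,z_d)$ which equals $1$ for $|z'|\le\varrho$ and vanishes for $|z'|\ge2\varrho$. The resulting $\psi_\circ$ has the required support and norm.

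By uniqueness in domains of dependence, the solution with datum $\psi_\circ$ equals the spinor corresponding to $\Psi$ in the cone $\{|z|\le\varrho-t\}$, as long as it exists. Since $\Psi$ is unbounded near the vertex, $T_*\le\varrho<\delta$. The last assertion of the theorem is the continuation criterion.
\end{proof}

\begin{remark}
The proof gives a solution which is smooth in a backward light cone and unbounded at its vertex. It does not show that this vertex is the first singular point of the solution on the whole space. We also make no claim about stability of the blow-up under perturbations of the datum.
\end{remark}

\section{Examples.}

The solution $\Psi$ takes values in an eigenspace of the Hermitian involution $\Gamma=i\alpha_1\alpha_2\beta$. Hence $\langle\Psi,Y\Psi\rangle=0$ for every matrix $Y$ which anticommutes with $\Gamma$. This extends Th.~\ref{t:main} to other nonlinearities, with no change in the proof.

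\subsection{Soler and Gross--Neveu models.}
For $d=3$ and $4\times4$ Dirac matrices, \eqref{soler} is the model of \cite{So}. For $d=2$ and Pauli matrices, it is the planar Gross--Neveu equation. Both blow up, with or without mass. Smooth solutions are global for $d=1$ \cite{Hu,ZZ}, so the condition $d\ge2$ is optimal.

\subsection{Thirring model.}
Here $\langle\psi,\beta\psi\rangle\beta\psi$ is replaced by
\[
|\psi|^2\psi-\sum_{j=1}^d\langle\psi,\alpha_j\psi\rangle\alpha_j\psi .
\]
On $\Psi$ the terms with $j\ge3$ vanish, because $\alpha_j$ anticommutes with $\Gamma$. For $\psi\in\mathbb C^2$ one has $\sum_{a=1}^3\langle\psi,\sigma_a\psi\rangle\sigma_a\psi=|\psi|^2\psi$. So the remaining terms equal $\langle\Psi,\beta\Psi\rangle\beta\Psi$. Thus Th.~\ref{t:main} holds for the Thirring model in every dimension $d\ge2$.

\subsection{Nambu--Jona-Lasinio model.}
Let $d=3$, $\gamma_5=-i\alpha_1\alpha_2\alpha_3$ and $Y=i\beta\gamma_5$. Add to \eqref{soler} any real multiple of $\langle\psi,Y\psi\rangle Y\psi$. Since $Y$ anticommutes with $\Gamma$, the new term vanishes on $\Psi$. So Th.~\ref{t:main} holds again, in particular for the chirally invariant combination.

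\appendix

\section{A weighted energy estimate.}

Let $h(\eta)=2C_1\e^{-2}\int_{-\infty}^\eta\mathbf 1_I$. For a field $w=(w_1,w_2)$ on a plane $\tau=\text{const}$, put
\begin{equation}\label{star}
\|w\|_h^2=\int e^{2h}J^\tau(w),\qquad\|w\|_*=\sum_{|\gamma|\le s}\e^{B|\gamma|}\|\p^\gamma w\|_h .
\end{equation}
Note that $\frac12|w|^2\le J^\tau(w)\le\frac32|w|^2$.

\begin{proposition}\label{p:energy}
Let $\psi_a$ satisfy \eqref{appr} and let $F=\cE(\psi_a)$. Suppose that $\psi_a+w$ is a smooth solution of \eqref{sys} for $\tau_0\le\tau\le\tau_1$, that all fields have compact support at each time, and that $\|w\|_{H^s}\le\e^N$. Then
\[
\|w(\tau_0)\|_*\le e^{C(\tau_1-\tau_0)}\Big(\|w(\tau_1)\|_*+C\int_{\tau_0}^{\tau_1}\|F\|_*\,d\tau\Big),
\]
where $C$ depends only on $C_1$.
\end{proposition}
\begin{proof}
Consider first the linearized system with a source $f=(f_1,f_2)$:
\begin{equation}\label{lin}
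\begin{aligned}
\p_0w_1+\tfrac12\p_yw_2&=S_aw_2+\dot Su_a+f_1,\\
\p_1w_2+\tfrac12\p_yw_1&=-S_aw_1-\dot Sv_a+f_2 .
\end{aligned}
\end{equation}
Here $S_a=\det(v_a,u_a)-m$ and $\dot S=\det(v_a,w_2)+\det(w_1,u_a)$. The terms with $S_a$ cancel in the divergence of the current:
\[
\operatorname{div}J(w)=2\dot S\,(w_1\cdot u_a-w_2\cdot v_a)+2w\cdot f .
\]
Therefore
\[
\operatorname{div}J(w)\ge-4|u_a|^2|w_1|^2-4|v_a|^2|w_2|^2-2|w||f| .
\]
By \eqref{current}, $J(w)\cdot\nabla\eta=|w_1|^2$. So the weight contributes $2h'|w_1|^2=4C_1\e^{-2}\mathbf 1_I|w_1|^2$, and this absorbs the large part of $4|u_a|^2|w_1|^2$. We obtain
\[
\operatorname{div}\big(e^{2h}J(w)\big)\ge-e^{2h}\big(4C_1|w|^2+2|w||f|\big).
\]
Integration over the planes $\tau=\text{const}$ gives
\begin{equation}\label{basic}
-\frac{d}{d\tau}\|w\|_h\le C\|w\|_h+C\|f\|_h .
\end{equation}

Now let $w$ be as in the statement. Each derivative $\p^\gamma w$ with $|\gamma|\le s$ solves \eqref{lin}. Its source consists of $-\p^\gamma F$ and of terms of two further kinds.

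The first kind is $\p^{\gamma_1}(\psi_a\psi_a)\,\p^{\gamma-\gamma_1}w$ with $\gamma_1\ne0$. By \eqref{appr}, after multiplication by $\e^{B|\gamma|}$ its $\|\cdot\|_h$-norm is at most
\[
C_N\e^{3|\gamma_1|-2}\|w\|_*\le C_N\e\|w\|_* .
\]

The second kind comes from the terms which are quadratic or cubic in $w$. We place the factor $w$ with the most derivatives in the weighted $L^2$-norm. The other factors $w$ carry at most $s/2\le s-2$ derivatives, so they are bounded by $C_N\e^N$ by Sobolev's inequality. By \eqref{appr}, these terms contribute at most $C_N\e^{N-1}\|w\|_*$.

For small $\e$, the two kinds together contribute at most $\|w\|_*$. Summing \eqref{basic} over $\gamma$ with the weights $\e^{B|\gamma|}$, we get
\[
-\frac{d}{d\tau}\|w\|_*\le C\|w\|_*+C\|F\|_* .
\]
Gr\"onwall's inequality completes the proof.
\end{proof}

\end{document}
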